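\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{mathtools,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\fL}{\mathfrak L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbK}{\mathbb K}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\DN}{\mathrm{DN}}
\let\phi=\varphi
\let\epsilon=\varepsilon

\title[A sharp converse to Courant's bound]{A sharp converse to Courant's bound for spectral minimal partitions}
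\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The energy $\fL_k$ of a spectral minimal $k$-partition is at least the $k$th eigenvalue $\lambda_k$. We prove the converse bound $\fL_k\le(\frac12+o(1))\lambda_k\log k$, uniformly over all weighted manifolds and metric graphs, and show that the constant $\frac12$ is optimal. In the plane we prove $\fL_k\le C\lambda_k$ with an absolute constant. Earlier bounds of this generality either lost a power of $k$ or produced fewer than $k$ domains. Our results also hold for magnetic and sign-weighted Laplacians, and they give the higher-order Cheeger inequality with its optimal dependence on $k$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a bounded open subset of $\bbR^n$ or a closed Riemannian manifold. Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of its Laplacian, with Dirichlet conditions in the first case. The \emph{minimal partition energy} of $\Omega$ is
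\begin{equation}\label{eq:Lk}
 \fL_k(\Omega)=\inf\Big\{\max_{1\le i\le k}\lambda_1(D_i) : D_1,\dots,D_k\subset\Omega\text{ open and pairwise disjoint}\Big\},
\end{equation}
where $\lambda_1(D)$ is the Dirichlet ground state energy of $D$. The min-max argument behind Courant's nodal domain theorem gives $\lambda_k\le\fL_k$. For regular planar domains, equality holds exactly when some eigenfunction for $\lambda_k$ has $k$ nodal domains \cite{HHOT}. Most eigenfunctions have fewer. The number of missing domains, called the nodal deficiency, was expressed by Berkolaiko, Cox, Helffer and Sundqvist \cite{BCHS} as the Morse index of a Dirichlet-to-Neumann map.

In this paper we determine how far the energy must be raised, in the worst case, to recover all of the missing domains. We begin with a special case.

\begin{theorem}\label{thm:special}
For every $\eta>0$ there is a constant $C(\eta)$, independent of $\Omega$ and of its dimension, such that
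\begin{equation}\label{eq:main}
 \fL_k\le\Big(\big(\tfrac12+\eta\big)\log k+C(\eta)\Big)\lambda_k\qquad\text{for all }k\ge1 .
\end{equation}
The number $\frac12$ cannot be lowered. If $\Omega\subset\bbR^2$, then $\fL_k\le C\lambda_k$ with an absolute constant $C$.
\end{theorem}

For a fixed $\Omega$ the ratio $\fL_k/\lambda_k$ stays bounded as $k\to\infty$, so the content of the theorem is its uniformity. The existence of a bound depending only on $k$ was conjectured by Miclo \cite{Mi08} for reversible Markov chains; see also \cite{DJM}. Lee, Oveis Gharan and Trevisan \cite{LOT} proved the conjecture with a factor $O(k^6)$. For the $k$-way Cheeger constant $h_k$ of a graph, defined below, they obtained
\begin{equation}\label{eq:LOT}
 h_k\le Ck^2\sqrt{\lambda_k},\qquad h_k\le C\sqrt{\lambda_{2k}\log k},
\end{equation}
and $h_k\le C\sqrt{\lambda_{2k}}$ for planar graphs. A bound of the second type was found independently by Louis, Raghavendra, Tetali and Vempala \cite{LRTV}. Bounds of the first type were carried over to manifolds in \cite{Mi15} and to magnetic Laplacians in \cite{LLPP}.

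These results either lose a power of $k$ or give up a fixed proportion of the domains. Whether all $k$ domains can be obtained from $\lambda_k$ with a polylogarithmic loss was left open in \cite{LOT}, and we know of no earlier solution. We obtain them with a single logarithm and the best leading constant.

The general statement covers graphs, and also the sign-weighted Laplacians that \cite{BCHS} attaches to non-bipartite partitions. It uses the following setting.

\begin{definition}\label{def:space}
A \emph{weighted space} consists of:
\begin{enumerate}[(i)]
\item a Riemannian manifold $X$, possibly incomplete or with boundary, or a locally finite metric graph $X$;
\item Radon measures $\mu$ and $\sigma$ on $X$, with $\sigma$ absolutely continuous with respect to volume (or length);
\item a line bundle $\cL$ on $X$ over $\bbK=\bbR$ or $\bbC$, with a metric and a compatible smooth connection $\nabla$.
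\end{enumerate}
We write $\cS$ for the space of compactly supported Lipschitz sections of $\cL$, and set
\[
 \|f\|^2=\int_X|f|^2\,d\mu,\qquad \cE(f)=\int_X|\nabla f|^2\,d\sigma .
\]
A \emph{$\lambda$-space} is a finite-dimensional subspace of $\cS$ on which $\|\cdot\|$ is a norm and $\cE(f)\le\lambda\|f\|^2$. For open $U\subset X$, we let $\lambda_k(U)$ be the infimum of all $\lambda$ for which there is a $k$-dimensional $\lambda$-space of sections vanishing outside $U$, with $\inf\varnothing=\infty$. We then define $\fL_k(U)$ by \eqref{eq:Lk}.
\end{definition}

Taking $X=\Omega$, the trivial bundle, and $\mu=\sigma$ equal to volume gives back the quantities above. Nontrivial bundles and connections give magnetic and Aharonov--Bohm operators. In all cases $\lambda_k\le\fL_k$. Our main result is the following converse.

\begin{theorem}\label{thm:general}
Let $X$ be a weighted space.
\begin{enumerate}
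\item For every $\eta>0$, the numbers $\fL_k(X)$ and $\lambda_k(X)$ satisfy \eqref{eq:main}, with $C(\eta)$ depending only on $\eta$.
\item If $X$ is a surface or a graph that embeds topologically in the closed orientable surface of genus $g$, then
\[
 \fL_k(X)\le C\log^2(g+2)\,\lambda_k(X)\qquad\text{for all }k\ge1,
\]
where $C$ is an absolute constant.
\end{enumerate}
\end{theorem}

We give two consequences. For a finite graph with positive edge weights $w_{uv}$ and no isolated vertices, put $\mu(v)=\sum_uw_{uv}$, let $\lambda_k$ be the $k$th eigenvalue of the normalized Laplacian, and define
\[
 h_k=\min_{S_1,\dots,S_k}\ \max_i\ \frac{w(\partial S_i)}{\mu(S_i)} .
\]
Here the $S_i$ are disjoint nonempty sets of vertices, and $\partial S$ is the set of edges leaving $S$. On a manifold without boundary, with a smooth positive density $\mu=\sigma$ and the trivial bundle, we define $h_k$ in the same way. There the infimum is over disjoint, relatively compact, smooth open sets, and $w(\partial S)$ is the weighted perimeter.

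\begin{corollary}\label{cor:cheeger}
For $k\ge2$ we have
\[
 h_k\le(1+o(1))\sqrt{\lambda_k\log k}\ \text{ on graphs},\qquad
 h_k\le(1+o(1))\sqrt{2\lambda_k\log k}\ \text{ on weighted manifolds},
\]
where $o(1)$ depends only on $k$ and tends to zero as $k\to\infty$. The constant in the second inequality is optimal. On planar graphs, $h_k\le C\sqrt{\lambda_k}$.
\end{corollary}

The order $\sqrt{\log k}$ is also optimal for graphs, by the examples in \cite{LOT,LRTV}.

The second consequence uses the terminology of \cite{BCHS}, which is recalled in Appendix~\ref{app}. It says that every nonpositive eigenvalue of the two-sided Dirichlet-to-Neumann map yields one additional domain, at a bounded cost in energy.

\begin{corollary}\label{cor:DN}
Let $\Omega\subset\bbR^2$ be bounded, with piecewise $C^2$ boundary. Consider a $\chi$-nodal $k$-partition of $\Omega$ with boundary set $\Gamma$ and eigenvalue $\lambda_*$. With an absolute constant $C$,
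\[
 \lambda_j(\Omega)\le\fL_j(\Omega)\le C\lambda_j(-\Delta^\chi)\qquad\text{for all }j\ge1 .
\]
In particular, if $\DN(\Gamma,\lambda_*,\chi)$ has $p$ nonpositive eigenvalues, counted with multiplicity, then $\fL_{k+p}(\Omega)\le C\lambda_*$.
\end{corollary}

\begin{remark}
Apart from the leading coefficient $\frac12$, our constants are large. The theorem therefore does not identify individual minimizers, as Sundqvist \cite{Su} recently did for $3$-partitions of the disk. Nor does it decide the hexagonal conjecture, which is known for convex polygonal cells \cite{Li}.
\end{remark}

\begin{remark}
Several of our tools are borrowed. Embedding $X$ by an orthonormal family and cutting along the direction of the embedding comes from \cite{LOT,LRTV}. Gaussian rounding was used for this purpose in \cite{LRTV}, and padded decompositions in \cite{LOT}. The use of pieces that cannot be subdivided is in the spirit of \cite{OT}. The main new step is Theorem~\ref{thm:reduction}. It sets aside all such pieces at once, losing one dimension of the spectral subspace for each. In what remains, every domain of low energy can be cut in two, and this makes up for the proportion of domains that is lost in rounding.
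\end{remark}

\subsection*{Outline}
Section~\ref{sec:prelim} collects facts about truncations and orthonormal families. In Section~\ref{sec:atoms} we remove the indivisible domains. The two parts of Theorem~\ref{thm:general} are proved in Sections~\ref{sec:round} and~\ref{sec:planar}. Section~\ref{sec:gauss} contains the examples showing optimality, which complete the proof of Theorem~\ref{thm:special}. In Appendix~\ref{app} we deduce the two corollaries.

\section{Preliminary analysis}\label{sec:prelim}

A \emph{tuple} is a finite list $H=(H_1,\dots,H_n)$ of elements of $\cS$. We write $|H|^2=\sum|H_i|^2$ and $|\nabla H|^2=\sum|\nabla H_i|^2$, and define $\|H\|$ and $\cE(H)$ accordingly. The same notation is used for scalar functions. Sections or functions are called \emph{disjoint} if at most one of them is nonzero at each point.

We use two standard facts without further comment. The gradient of a Lipschitz section vanishes almost everywhere on its zero set. A continuous, compactly supported section belongs to $\cS$ if it is locally Lipschitz, with bounded gradient, on the set where it is nonzero.

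\subsection{Truncation}
For a tuple $H$ and a locally Lipschitz function $z\ge0$, put
\[
 H\wedge z=\min\{1,z/|H|\}\,H,
\]
with the value $0$ where $H=0$. Thus $|H\wedge z|=\min\{|H|,z\}$.

\begin{lemma}\label{lem:trunc}
$H\wedge z$ is a tuple, and almost everywhere
\[
 \big|\nabla|H|\big|\le|\nabla H|,\qquad
 |\nabla(H\wedge z)|^2\le|\nabla H|^2+|\nabla z|^2,\qquad
 |\nabla(H-H\wedge z)|\le|\nabla H|+|\nabla z| .
\]
\end{lemma}

\begin{proof}
The projection of $H$ onto the ball of radius $z$ is jointly Lipschitz in $(H,z)$, so $H\wedge z$ is a tuple. Where $H\ne0$, put $\hat H=H/|H|$. For real $w$ we have
\begin{equation}\label{eq:polar}
 |\nabla(w\hat H)|^2=|\nabla w|^2+w^2|\nabla\hat H|^2 .
\end{equation}
Taking $w=|H|$ gives the first inequality. On $\{|H|>z\}$, the other two follow by comparing this case with $w=z$ and $w=|H|-z$. On $\{|H|\le z\}$ we have $H\wedge z=H$.
\end{proof}

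\subsection{Frames}\label{sec:frames}
A \emph{frame} of a $d$-dimensional $\lambda$-space $E$ is an orthonormal basis $F$, viewed as a tuple. It satisfies
\[
 \|F\|^2=d,\qquad \cE(F)\le\lambda d .
\]
The functions $|F|$ and $|\nabla F|$ do not depend on the choice of frame. Hence a frame $G$ of a subspace of $E$ satisfies $|G|\le|F|$ and $|\nabla G|\le|\nabla F|$.

If $F(x)\ne0$, then $F(x)$ determines a line $\Phi(x)$ in $\bbK^d$. Let $f_x\in E$ be a unit vector orthogonal to all elements of $E$ that vanish at $x$. Using a frame whose first element is $f_x$, we see that
\begin{equation}\label{eq:rho}
 \rho(x,y):=\frac{|f_x(y)|}{|F(y)|}
\end{equation}
is the cosine of the angle between $\Phi(x)$ and $\Phi(y)$.

\section{Removing the indivisible domains}\label{sec:atoms}

\subsection{Statement of the reduction}
The goal of this section is the following theorem.

\begin{theorem}\label{thm:reduction}
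Let $0<\epsilon\le1$, $K=10^9\epsilon^{-4}$ and $R\ge\lambda>\lambda_k(X)$. Suppose that $\fL_k(X)>KR$. Then there are a $\lambda$-space $E$ of some dimension $1\le d\le k$, with frame $F$, and a compactly supported Lipschitz function $b\ge0$ with
\begin{equation}\label{eq:b}
 \|b\|^2\le\epsilon^2d,\qquad\cE(b)\le\epsilon^2Rd,
\end{equation}
such that the open set $Y=\{|F|>b\}$ satisfies
\begin{equation}\label{eq:Y}
 \fL_k(X)\le\fL_d(Y)\qquad\text{and}\qquad\fL_{\lceil d/2\rceil}(Y)\ge R .
\end{equation}
\end{theorem}

After dividing $\sigma$ by $R$, we may assume throughout this section that $R=1$. We put
\begin{equation}\label{eq:delta}
 \delta=\sqrt{8/K},\qquad M=3/\epsilon,\qquad\text{so that}\quad M\ge3,\quad\delta M^2\le10^{-3}.
\end{equation}

\subsection{Atoms}

\begin{definition}
An \emph{atom} is a section $\phi\in\cS$ with $\|\phi\|=1$ and $\cE(\phi)\le1$, such that $U=\{\phi\ne0\}$ satisfies $\fL_2(U)\ge K$. Two atoms, with corresponding sets $U$ and $U'$, are \emph{independent} if $\lambda_1(U\cap U')\ge K$.
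\end{definition}

A tuple of moderate energy that is dominated by an atom is close to a multiple of it. The estimate does not depend on the length of the tuple.

\begin{lemma}\label{lem:gap}
Let $\phi$ be an atom and let $H$ be an $n$-tuple with $|H|\le N|\phi|$. Then there is $a\in\bbK^n$ with
\[
 \|H-a\phi\|\le\delta\big(\cE(H)^{1/2}+3N\big).
\]
\end{lemma}

\begin{proof}
On $U=\{\phi\neq0\}$ write $H=h\phi$, where $h\colon U\to\bbK^n$. Then $|h|\le N$ and $|\phi||\nabla h|\le|\nabla H|+N|\nabla\phi|$. Let $h_\alpha$ be the real coordinates of $h$. By continuity, there is $a_\alpha\in\bbR$ such that the two disjoint sections $(h_\alpha-a_\alpha)_\pm\phi\in\cS$ have the same norm. If this norm is positive, then one of the two has Rayleigh quotient at least $K$, because $\fL_2(U)\ge K$. In either case
\[
 \tfrac K2\|(h_\alpha-a_\alpha)\phi\|^2\le\cE\big((h_\alpha-a_\alpha)\phi\big).
\]
Let $a$ have coordinates $a_\alpha$ and put $e=\|H-a\phi\|$, so that $|a|\le N+e$. Summing over $\alpha$ and using the product rule gives
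\[
 \sqrt{K/2}\;e\le\Big(\int_U|\phi|^2|\nabla h|^2d\sigma\Big)^{1/2}+N+|a|\le\cE(H)^{1/2}+3N+e .
\]
Since $\sqrt{K/2}-1\ge1/\delta$, the lemma follows.
\end{proof}

\subsection{Separating independent atoms}
Independent atoms may overlap, and any number of them may meet at one point. We now make them disjoint, at a cost that does not depend on how many there are.

\begin{proposition}\label{prop:sep}
Let $\phi_1,\dots,\phi_m$ be pairwise independent atoms. There are disjoint Lipschitz functions $z_1,\dots,z_m$ with
\begin{equation}\label{eq:z}
 0\le z_j\le|\phi_j|,\qquad\|z_j\|\ge\tfrac12,\qquad\cE(z_j)\le3 .
\end{equation}
\end{proposition}

\begin{proof}
We use induction on $m$. For $m=1$ take $z_1=|\phi_1|$. For $m\ge2$, let $z_1,\dots,z_{m-1}$ be given by the induction hypothesis, and put $z_m=|\phi_m|$. These functions satisfy \eqref{eq:z}, and at most two of them are nonzero at any point. We use them only to estimate a new family, which is built directly from the $\phi_j$. This is why the constants do not deteriorate.

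Apply Lemma~\ref{lem:gap} to $\phi_j\wedge z_j$, which has energy at most $4$, and take moduli. We obtain $a_j\ge0$ with $\big\|z_j-a_j|\phi_j|\big\|\le5\delta$. Then $a_j\ge\frac12-5\delta\ge\frac13$, and so
\begin{equation}\label{eq:cover}
 \big\|(|\phi_j|-3z_j)_+\big\|\le15\delta .
\end{equation}

For $c$ in the simplex $\Sigma=\{c\in[0,1]^m:\sum c_j=1\}$, write $|c|^2=\sum c_j^2$. Let $V=(c_1\phi_1,\dots,c_m\phi_m)$, let $V_j$ be $V$ with its $j$th entry omitted, and define
\[
 y_j=\big(c_j|\phi_j|-|V_j|\big)_+ .
\]
Where $y_j>0$ we have $c_j|\phi_j|>c_i|\phi_i|$ for all $i\ne j$, so the $y_j$ are disjoint. Also $|\nabla y_j|^2\le2|\nabla V|^2$, and therefore
\begin{equation}\label{eq:yenergy}
 \sum_j\cE(y_j)\le2\cE(V)\le2|c|^2 .
\end{equation}

Each entry of $V_j\wedge(3c_jz_j)$ vanishes outside $\{\phi_i\ne0\}\cap\{\phi_j\ne0\}$ for some $i\ne j$. Independence and Lemma~\ref{lem:trunc} give
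\[
 K\sum_j\|V_j\wedge(3c_jz_j)\|^2\le\sum_j\Big(\int_{\{z_j>0\}}|\nabla V|^2d\sigma+27c_j^2\Big)\le29|c|^2 .
\]
Moreover,
\[
 0\le c_j|\phi_j|-y_j=\min\{c_j|\phi_j|,|V_j|\}\le|V_j\wedge(3c_jz_j)|+c_j(|\phi_j|-3z_j)_+ .
\]
Since $\sqrt{29/K}\le2\delta$, these estimates and \eqref{eq:cover} yield
\begin{equation}\label{eq:ymass}
 \sum_j\big\|c_j|\phi_j|-y_j\big\|^2\le(17\delta)^2|c|^2<\tfrac1{12}|c|^2 .
\end{equation}
By \eqref{eq:yenergy} and \eqref{eq:ymass}, the sets
\[
 O_j=\Big\{c\in\Sigma:\ \cE(y_j)+12\big\|c_j|\phi_j|-y_j\big\|^2<3c_j^2\Big\}
\]
cover $\Sigma$. Clearly $O_j\subset\{c_j>0\}$.

We check that $O_j$ is open in $\Sigma$. By dominated convergence, it suffices to show that $\nabla y_j$ converges almost everywhere along any sequence $c^{(n)}\to c$. The gradient of $|V_j|$ converges on the set where the limiting tuple $V_j$ is nonzero. On the remaining set $\nabla V_j=0$ almost everywhere, so convergence follows from the first inequality in Lemma~\ref{lem:trunc}. The same argument then applies to the positive part of $c_j|\phi_j|-|V_j|$.

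The Knaster--Kuratowski--Mazurkiewicz lemma \cite{KKM} implies that closed sets $Q_j\subset\{c_j>0\}$, $1\le j\le m$, which cover $\Sigma$ have a common point. Shrinking the open cover $\{O_j\}$ to a closed one, we find $c\in\bigcap_jO_j$. For this $c$ the functions $y_j/c_j$ are disjoint and satisfy \eqref{eq:z}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:reduction}}
We first show that one linear condition is enough to keep a tuple away from an atom.

\begin{lemma}\label{lem:shield}
Let $\phi$ be an atom, let $z$ satisfy \eqref{eq:z} with respect to $\phi$, and put $D=\{z>0\}$ and $\zeta=\phi\wedge z$. Suppose that every entry of the tuple $H$ is orthogonal to $\zeta$ in $L^2(\mu)$, and that
\[
 \int_D|H|^2d\mu+\int_D|\nabla H|^2d\sigma\le M^2 .
\]
Then $\lambda_1(\{z>|H|\})<K$.
\end{lemma}

\begin{proof}
Put $N=8M^2$ and $H'=H\wedge(Nz)$. Then $|H'|\le N|\phi|$ and $\cE(H')\le M^2+3N^2\le4N^2$. By Lemma~\ref{lem:gap} and \eqref{eq:delta}, there is a vector $a$ with
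\[
 e:=\|H'-a\phi\|\le5N\delta\le\tfrac1{25}.
\]
Since $\langle H,\zeta\rangle=0$, the vector $\langle H',\zeta\rangle$ satisfies
\[
 |\langle H',\zeta\rangle|\le\int(|H|-Nz)_+\,z\,d\mu\le\frac1{4N}\int_D|H|^2d\mu\le\frac1{32}.
\]
We also have $\langle\phi,\zeta\rangle\ge\|z\|^2$. Hence $|a|\|z\|^2\le\frac1{32}+e\|z\|$, which gives $|a|\le\frac18+2e$. It follows that
\[
 \big\|\min\{|H|,z\}\big\|\le\|H'\|\le\tfrac18+3e\le\tfrac14 .
\]
Thus $z'=(z-|H|)_+$ has norm at least $\frac14$. The section $\phi\wedge z'$ has modulus $z'$ and energy at most $1+2(3+M^2)\le3M^2$. Its Rayleigh quotient is at most $48M^2<K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
If there were $k$ pairwise independent atoms, the sections $\phi_j\wedge z_j$ from Proposition~\ref{prop:sep} would give $\fL_k(X)\le16$, contrary to our assumption. Let $\phi_1,\dots,\phi_m$ be a pairwise independent family of the largest possible size. Then $0\le m<k$, and we put $d=k-m$. Choose $z_j$ by Proposition~\ref{prop:sep}, and let $D_j=\{z_j>0\}$.

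Since $\lambda>\lambda_k(X)$, there is a $\lambda$-space of dimension $k$. It has a $d$-dimensional subspace $E$ orthogonal to all the sections $\phi_j\wedge z_j$. Let $F$ be a frame of $E$, and define $s_j>0$ and $b$ by
\[
 M^2s_j^2=\frac1m+\int_{D_j}|F|^2d\mu+\int_{D_j}|\nabla F|^2d\sigma,\qquad b=\sum_{j=1}^ms_jz_j .
\]
(If $m=0$, then $b=0$.) The $D_j$ are disjoint and $\lambda\le1$, so $\sum s_j^2\le3d/M^2=\epsilon^2d/3$. This proves \eqref{eq:b}.

By Lemma~\ref{lem:shield} with $H=F/s_j$, the sets $D_j'=\{s_jz_j>|F|\}$ satisfy $\lambda_1(D'_j)<K$. They are disjoint from each other and from $Y$. Hence $\fL_k(X)\le\max\{K,\fL_d(Y)\}$. Since $\fL_k(X)>K$, this gives
\begin{equation}\label{eq:first}
 K<\fL_k(X)\le\fL_d(Y).
\end{equation}

We claim that no atom vanishes outside $Y$. Suppose $\phi$ is such an atom, and write $U=\{\phi\neq0\}$ and $U_j=\{\phi_j\ne0\}$. Then $U\cap U_j$ and $D'_j$ are disjoint open subsets of $U_j$. As $\fL_2(U_j)\ge K>\lambda_1(D_j')$, we must have $\lambda_1(U\cap U_j)\ge K$. So $\phi$ is independent of every $\phi_j$, which contradicts the choice of $m$.

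Finally, suppose that $\fL_{\lceil d/2\rceil}(Y)<1$. Then there are $\lceil d/2\rceil$ disjoint sections $\psi_i$ of unit norm and energy less than $1$, all vanishing outside $Y$. None of them is an atom, so each set $\{\psi_i\ne0\}$ contains two disjoint open sets with $\lambda_1<K$. This gives $\fL_d(Y)<K$, contradicting \eqref{eq:first}.
\end{proof}

\section{Gaussian rounding: proof of Theorem~\ref{thm:general}(1)}\label{sec:round}

Fix $0<\eta\le\frac1{10}$ and $\lambda>\lambda_k(X)$, and set
\begin{equation}\label{eq:const}
 L=\frac1\eta,\qquad\tau=\frac{\eta^3e^{-2L}}{12},\qquad\epsilon=\frac{\sqrt\tau}{100},\qquad\rho_0=\Big(1+\frac{\epsilon^2}{16}\Big)^{-1/2},\qquad R=\epsilon^{-4}\lambda .
\end{equation}
We assume for now that $\fL_k(X)>KR$, and take $E,F,d,b,Y$ from Theorem~\ref{thm:reduction}. The second inequality in \eqref{eq:Y} will show that a large subspace of $E$ is spread out. From this subspace we construct $d$ domains in $Y$.

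\subsection{A diffuse subspace}
We call a subspace of $E$, with frame $G$, \emph{diffuse} if each of its unit vectors $f$ satisfies
\[
 \int_{\{|f|>\rho_0|G|\}}|G|^2\,d\mu\le\tau .
\]

\begin{proposition}\label{prop:diffuse}
$E$ has a diffuse subspace of dimension greater than $d/4$.
\end{proposition}

\begin{proof}
Suppose not, and let $q=\lceil3d/4\rceil$. Starting from $E_1=E$, we choose for $i=1,\dots,q$ a unit vector $f_i\in E_i$ showing that $E_i$ is not diffuse, and let $E_{i+1}$ be its orthogonal complement in $E_i$. This is possible because $\dim E_i\ge d-q+1>d/4$. Let $F_i$ be a frame of $E_i$, so that $|F_i|^2=|f_i|^2+|F_{i+1}|^2$. By the choice of $\rho_0$,
\[
 A_i:=\{|f_i|>\rho_0|F_i|\}=\big\{|F_{i+1}|<\tfrac\epsilon4|f_i|\big\},\qquad\int_{A_i}|f_i|^2d\mu\ge\rho_0^2\tau\ge\frac\tau2 .
\]
Define
\[
 B=\epsilon|F|+b,\qquad w_i=\big(|f_i|-\epsilon^{-1}|F_{i+1}|-B\big)_+,\qquad\psi_i=f_i\wedge w_i .
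\]
Then $|\psi_i|=w_i$, and $\psi_i$ vanishes outside $Y$. If $w_j(x)>0$ and $i<j$, then at $x$ we have $|F_{i+1}|\ge|f_j|>\epsilon|F|\ge\epsilon|f_i|$, so $w_i(x)=0$. Thus the $\psi_i$ are disjoint.

We first bound their norms from below. Let $A_i'=A_i\cap\{|f_i|<4B\}$. On $A_i\setminus A_i'$ we have $w_i\ge\frac12|f_i|$. On $A_i$ we have $|f_j|<\frac14|f_i|$ for all $j>i$. Summing a geometric series at each point gives $\sum_i|f_i|^2\mathbf 1_{A_i'}\le32B^2$, and hence by \eqref{eq:b}
\[
 \sum_i\int_{A_i'}|f_i|^2d\mu\le128\epsilon^2d .
\]
At most $512\epsilon^2d/\tau\le d/8$ of these integrals exceed $\tau/4$. For all other $i$ we have $\|\psi_i\|^2\ge\tau/16$.

Next, $|\nabla w_i|\le3\epsilon^{-1}|\nabla F|+|\nabla b|$. Disjointness and Lemma~\ref{lem:trunc} give
\[
 \sum_i\cE(\psi_i)\le19\epsilon^{-2}\cE(F)+2\cE(b)\le21\epsilon^2Rd .
\]
So at most $336\epsilon^2d/\tau\le d/8$ indices satisfy $\cE(\psi_i)\ge R\tau/16$.

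At least $q-d/4\ge d/2$ indices remain, and for them $\cE(\psi_i)<R\|\psi_i\|^2$. This contradicts the second inequality in \eqref{eq:Y}.
\end{proof}

\subsection{Gaussian estimates}
Let $Z,Z'$ be independent standard Gaussian vectors in $\bbK$, viewed as $\bbR$ or $\bbR^2$. Put $\Xi(r)=-\log\bbP(|Z|>r)$, so that $\Xi(|Z|)$ has the exponential distribution of mean one. For $0\le\rho\le1$ let $Z_\rho=\rho Z+\sqrt{1-\rho^2}\,Z'$ and
\[
 p_t(\rho)=\bbP\big(\Xi(|Z|)>t,\ \Xi(|Z_\rho|)>t\big).
\]

\begin{lemma}\label{lem:gauss}
If $\Xi(r)\ge2$, then $r\ge1$ and $\Xi'(r)^2\le2\Xi(r)+3$. Moreover, there is $t_0\ge2$, depending only on $\eta$, such that
\begin{equation}\label{eq:pair}
 e^tp_t(\rho)\le e^{-t}+\tau\rho^2+\mathbf 1_{\{\rho>\rho_0\}}\qquad\text{for }t\ge t_0,\ 0\le\rho\le1 .
\end{equation}
\end{lemma}

\begin{proof}
For $\bbK=\bbC$ we have $\Xi(r)=r^2/2$. For $\bbK=\bbR$, the usual Gaussian tail bounds give $\Xi(r)\ge r^2/2$, $\Xi'(r)\le r+1/r$ and $\Xi(1)<2$. The first claim follows.

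For $\rho>\rho_0$, inequality \eqref{eq:pair} holds because $p_t\le e^{-t}$. The indicator of $\{\Xi(|\cdot|)>t\}$ is even, so its Hermite expansion and Mehler's formula give $p_t(\rho)=e^{-2t}+\sum_{j\ge1}c_j\rho^{2j}$ with $c_j\ge0$. Thus
\[
 p_t(\rho)\le e^{-2t}+(\rho/\rho_0)^2p_t(\rho_0)\qquad\text{for }\rho\le\rho_0 .
\]
It remains to show that $e^tp_t(\rho_0)\to0$ as $t\to\infty$. Define $r_t$ by $\Xi(r_t)=t$, so that $r_t^2=(2+o(1))t$. The covariance of $(Z,Z_{\rho_0})$ has largest eigenvalue $1+\rho_0<2$. Therefore
\[
 p_t(\rho_0)\le\bbP\big(|Z|^2+|Z_{\rho_0}|^2>2r_t^2\big)\le\exp\Big(-\frac{(2+o(1))\,t}{1+\rho_0}\Big)=o(e^{-t}).\qedhere
\]
\end{proof}

\subsection{Construction of the domains}
Choose an integer $N_0$, depending only on $\eta$, with $N_0/\eta\ge\max\{e^{t_0},1/\tau\}$. Put
\begin{equation}\label{eq:t}
 N=N_0k,\qquad t=\log(N/\eta),\qquad\Lambda_0=3R+2\lambda+\big(\tfrac14+\pi^2\eta^2\big)(2t+2L+3)\lambda .
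\end{equation}
Then $t\ge t_0$, $Ne^{-t}=\eta$ and $ke^{-t}\le\tau$.

\begin{proposition}\label{prop:round}
We have $\fL_d(Y)\le\Lambda:=\dfrac{1+\eta}{1-3\eta}\,\Lambda_0$.
\end{proposition}

\begin{proof}
Let $G=(f_1,\dots,f_n)$ be a frame of a diffuse subspace with $n>d/4$. The function $a=(|G|-b)_+$ vanishes outside $Y$. By \eqref{eq:b},
\begin{equation}\label{eq:a}
 \|a\|^2\ge(1-2\epsilon)^2n\ge(1-\eta)n,\qquad\cE(a)\le2\lambda n+8\epsilon^2Rn\le3Rn .
\end{equation}
Let $\theta(s)=\sqrt{2/L}\,e^{s/2}\sin(\pi s/L)$ for $0\le s\le L$, and $\theta(s)=0$ otherwise. Then $\theta^2\le e^L$, and
\begin{equation}\label{eq:theta}
 \int\theta(s)^2e^{-s}ds=1,\qquad\int\theta'(s)^2e^{-s}ds=\tfrac14+\pi^2\eta^2 .
\end{equation}

\emph{Step 1: one random section.} Let $\gamma_1,\dots,\gamma_n$ be independent copies of $Z$. On $\{G\ne0\}$ define
\[
 f=\sum_i\gamma_if_i,\qquad r=\frac{|f|}{|G|},\qquad\xi=\Xi(r),\qquad\psi=a\,\theta(\xi-t)\frac f{|f|},
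\]
and set $\psi=0$ where $f=0$. The factor multiplying $a$ is a Lipschitz function of $G/|G|$, and $a\le|G|$. Hence $\psi\in\cS$. At each point of $\{G\neq0\}$ the variable $\xi$ is exponential, so
\begin{equation}\label{eq:onemass}
 \bbP(\xi>t)=e^{-t},\qquad\bbE|\psi|^2=e^{-t}a^2 .
\end{equation}

Fix a point $x$ where $G$ and $a$ are differentiable and $G(x)\ne0$. The law of $f$ does not depend on the frame, so we may assume that $f_2,\dots,f_n$ vanish at $x$. We identify the fiber at $x$ with $\bbK$ so that $f_1(x)=|G(x)|$. At $x$ we then have
\[
 r=|\gamma_1|,\qquad|G|\,\nabla r=\operatorname{Re}\Big(\frac{\bar\gamma_1}{|\gamma_1|}\sum_{i\ge2}\gamma_i\nabla f_i\Big).
\]
Conditionally on $\gamma_1$, the vector $|G|\nabla r$ has mean zero and mean square at most $|\nabla G|^2$. If $r\ge1$, the conditional mean of $|\nabla f|^2$ is at most $2r^2|\nabla G|^2$. Since $|\nabla(f/|f|)|\le|\nabla f|/|f|$, the conditional mean of $|G|^2|\nabla(f/|f|)|^2$ is then at most $2|\nabla G|^2$.

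Now expand $|\nabla\psi|^2$ using \eqref{eq:polar}. The term containing $\nabla a\cdot\nabla r$ has mean zero. Only values $\xi\in[t,t+L]$ contribute, and for these Lemma~\ref{lem:gauss} applies. We obtain
\[
 \bbE|\nabla\psi|^2\le\bbE\big[\theta(\xi-t)^2\big]\big(|\nabla a|^2+2|\nabla G|^2\big)+\bbE\big[\theta'(\xi-t)^2\big](2t+2L+3)|\nabla G|^2 .
\]
Integrating, and using \eqref{eq:a} and \eqref{eq:theta}, gives
\begin{equation}\label{eq:oneenergy}
 \bbE\,\cE(\psi)\le e^{-t}\Lambda_0n .
\end{equation}

We also need a fourth moment. Let $\nu=|G|^2\mu$, a measure of mass $n$, and define $\rho(x,y)$ by \eqref{eq:rho} for the frame $G$. The probability that $\xi>t$ at both $x$ and $y$ is $p_t(\rho(x,y))$. For each $x$ with $G(x)\ne0$,
\[
 \int\rho(x,y)^2d\nu(y)=\|f_x\|^2=1,\qquad\nu\{y:\rho(x,y)>\rho_0\}\le\tau,
\]
the latter because the subspace is diffuse. Since $\|\psi\|^2\le e^L\nu\{\xi>t\}$, inequality \eqref{eq:pair} gives
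\begin{equation}\label{eq:fourth}
 \bbE\|\psi\|^4\le e^{2L}\iint p_t(\rho)\,d\nu\,d\nu\le e^{2L}e^{-t}n\,(ne^{-t}+2\tau)\le3\tau e^{2L}e^{-t}n .
\end{equation}

\emph{Step 2: disjoint copies.} Let $\psi_1,\dots,\psi_N$ be independent copies of $\psi$, and put
\[
 u_i=\psi_i-\psi_i\wedge\Big(\sum_{j\ne i}|\psi_j|\Big).
\]
Then $|u_i|=(|\psi_i|-\sum_{j\ne i}|\psi_j|)_+$, so the $u_i$ are disjoint and vanish outside $Y$. At a given point, all $\psi_j$ with $j\ne i$ vanish with probability at least $1-Ne^{-t}=1-\eta$, independently of $\psi_i$. By \eqref{eq:a} and \eqref{eq:onemass},
\begin{equation}\label{eq:mass}
 \bbE\sum_i\|u_i\|^2\ge\eta(1-\eta)^2n\ge\eta(1-2\eta)n .
\end{equation}
Disjointness and Lemma~\ref{lem:trunc} give $\sum_i|\nabla u_i|^2\le(\sum_j|\nabla\psi_j|)^2$. At almost every point, $\nabla\psi$ is nonzero with probability at most $e^{-t}$, so that $(\bbE|\nabla\psi|)^2\le e^{-t}\bbE|\nabla\psi|^2$. Hence, by independence and \eqref{eq:oneenergy},
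\begin{equation}\label{eq:energy}
 \bbE\sum_i\cE(u_i)\le N(1+Ne^{-t})\,\bbE\,\cE(\psi)\le\eta(1+\eta)\Lambda_0n=\eta(1-3\eta)\Lambda n .
\end{equation}

\emph{Step 3: counting.} Let $I$ be the set of $i$ with $\cE(u_i)<\Lambda\|u_i\|^2$. For $i\notin I$ we have $\|u_i\|^2\le\cE(u_i)/\Lambda$, so \eqref{eq:mass} and \eqref{eq:energy} give $\bbE\sum_{i\in I}\|u_i\|^2\ge\eta^2n$. By the Cauchy--Schwarz inequality, \eqref{eq:fourth} and the choice of $\tau$,
\[
 \eta^4n^2\le\bbE(\#I)\cdot\bbE\sum_i\|\psi_i\|^4\le\bbE(\#I)\cdot3\tau e^{2L}\eta n=\bbE(\#I)\cdot\frac{\eta^4n}4 .
\]
Thus $\#I\ge4n>d$ for some outcome, which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}(1)]
Either $\fL_k(X)\le KR$, or else \eqref{eq:Y} and Proposition~\ref{prop:round} give $\fL_k(X)\le\Lambda$. The quantities $K$, $L$, $R/\lambda$ and $t-\log k$ depend only on $\eta$. In both cases, therefore,
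\[
 \fL_k(X)\le\Big(\frac{1+\eta}{1-3\eta}\big(\tfrac12+2\pi^2\eta^2\big)\log k+C(\eta)\Big)\lambda .
\]
We let $\lambda\downarrow\lambda_k(X)$. The coefficient of $\log k$ tends to $\frac12$ as $\eta\to0$, and \eqref{eq:main} follows.
\end{proof}

\section{Surfaces and planar graphs: proof of Theorem~\ref{thm:general}(2)}\label{sec:planar}

We use the following decomposition theorem. It is due to Klein, Plotkin and Rao \cite{KPR} for planar graphs and to Lee and Sidiropoulos \cite{LS} in higher genus; see \cite[Section~2]{LOT} for this formulation.

\begin{lemma}\label{lem:padded}
There is an absolute constant $C_0\ge2$ such that the following holds with $\alpha=C_0\log(g+2)$. Consider a finite graph of genus at most $g$ with positive edge lengths, equipped with its path metric, and let $\ell>0$. Then there is a random partition of the vertices into sets of diameter at most $\ell$ such that, for each vertex $v$, the ball of radius $\ell/\alpha$ about $v$ lies in a single part with probability at least $0.99$.
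\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:general}(2)]
Let $\lambda>\lambda_k(X)$, $\epsilon=1/100$ and $R=10^5\alpha^2\lambda$. It suffices to prove $\fL_k(X)\le KR$. Suppose this fails, and take $E,F,d,b,Y$ from Theorem~\ref{thm:reduction}. By \eqref{eq:b}, for small $\kappa>0$ the function
\[
 a=(0.99|F|-b-\kappa)_+
\]
satisfies $\|a\|^2\ge0.95d$. It vanishes outside $Y$ and outside the compact set $Q=\{|F|\ge\kappa\}$.

Give the space of lines in $\bbK^d$ the angle metric. The map $\Phi$ of Section~\ref{sec:frames} is locally Lipschitz on $W=\{F\ne0\}$, and $|F||d\Phi|\le|\nabla F|$. Fix a smooth triangulation of $X$. Call a path \emph{polygonal} if it consists of finitely many segments, each affine in a simplex. For $x,y\in W$, let $d_F(x,y)\in[0,\infty]$ be the infimum of the lengths of the $\Phi$-images of polygonal paths from $x$ to $y$ in $W$.

The pseudometric $d_F$ is at least the angle between $\Phi(x)$ and $\Phi(y)$. Locally it is at most a constant times the distance in $X$. So a function that is $1$-Lipschitz for $d_F$ is locally Lipschitz. Differentiating along parallel segments, in a countable dense set of directions, shows that its gradient is at most $|\nabla F|/|F|$ almost everywhere.

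Put $r=1/(100\alpha)$. Choose a finite set $S\subset Q$ such that every point of $Q$ is within $d_F$-distance $r$ of $S$. Join each pair $x,y\in S$ with $d_F(x,y)<\infty$ by a polygonal path whose $\Phi$-image has length less than $d_F(x,y)+r$. After subdivision, the union of $S$ and these paths is a finite graph embedded in $X$, so its genus is at most $g$. Give each edge the length of its $\Phi$-image, increased very slightly so as to be positive. On $S$, the resulting path metric lies between $d_F$ and $d_F+r$.

Apply Lemma~\ref{lem:padded} to this graph with $\ell=1/10$. Let $S_i$ consist of the points of $S$ whose ball of radius $10r$ lies in the $i$th part, and discard the empty $S_i$. Distinct sets $S_i$ are at $d_F$-distance at least $9r$. Hence the functions
\[
 \beta_i=\min\big\{1,\,(2-d_F(\cdot,S_i)/r)_+\big\}
\]
are disjoint. At each point of $Q$, one of them equals $1$ with probability at least $0.99$. We may therefore fix an outcome with $\sum_i\|\beta_ia\|^2\ge0.9d$.

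Choose $x_i\in S_i$. Where $\beta_i>0$ we have $d_F(x_i,\cdot)\le0.12$, so \eqref{eq:rho} gives $|f_{x_i}|\ge\cos(0.12)|F|\ge a$. The sections $\psi_i=f_{x_i}\wedge(\beta_ia)$ are thus disjoint, vanish outside $Y$, and satisfy
\[
 \|\psi_i\|\le\|f_{x_i}\|=1,\qquad\sum_i\|\psi_i\|^2\ge0.9d .
\]
Since $|\nabla(\beta_ia)|\le101\alpha|\nabla F|+|\nabla b|$, Lemma~\ref{lem:trunc} gives
\[
 \sum_i\cE(\psi_i)\le3\cdot10^4\alpha^2\lambda d+2\epsilon^2Rd\le0.4Rd .
\]
The indices with $\cE(\psi_i)\ge R\|\psi_i\|^2$ therefore contribute at most $0.4d$ to $\sum\|\psi_i\|^2$. Every other index contributes at most $1$, so there are at least $d/2$ other indices. This contradicts the second inequality in \eqref{eq:Y}.
\end{proof}

\section{Partitions of spheres and of Gauss space}\label{sec:gauss}

We now check the optimality statements. As in the lower bounds of \cite{LOT,Mi15}, the examples are spaces with a logarithmic Sobolev inequality and a second eigenvalue of high multiplicity.

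Let $\mu=\sigma$ be normalized volume on the unit sphere $\mathbb S^n$, $n\ge2$, or the standard Gaussian measure on $\bbR^n$. In both cases $\lambda_2=\dots=\lambda_{n+1}$, the common value being $n$ for the sphere and $1$ for Gauss space. Both satisfy
\[
 \int f^2\log f^2\,d\mu\le\frac2{\lambda_2}\,\cE(f)\qquad\text{whenever }\|f\|=1;
\]
see \cite[Chapter~5]{BGL}. If $f$ vanishes outside $D$, then Jensen's inequality bounds the left side below by $\log(1/\mu(D))$. Among $k$ disjoint sets, one has measure at most $1/k$. Hence
\[
 \fL_k\ge\tfrac12\lambda_k\log k\qquad\text{for }2\le k\le n+1 .
\]
Together with Theorem~\ref{thm:general}, this proves Theorem~\ref{thm:special}. In other words, the best constant in the inequality $\fL_k\le C_k\lambda_k$ satisfies
\begin{equation}\label{eq:Ck}
 C_k=\big(\tfrac12+o(1)\big)\log k,
\end{equation}
whether it is taken over closed manifolds or over all weighted spaces.

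For the Cheeger constant, let $r_k$ be such that $\{x_1>r_k\}$ has Gaussian measure $1/k$. Then $r_k\sim\sqrt{2\log k}$. A half-space $\{x_1>r\}$ has weighted perimeter at least $r$ times its measure. Half-spaces minimize Gaussian perimeter among sets of given measure \cite[Chapter~8]{BGL}, so $h_k\ge r_k$. On Gauss space of dimension $n\ge k-1$ we thus have
\begin{equation}\label{eq:hlower}
 h_k\ge(1-o(1))\sqrt{2\lambda_k\log k}.
\end{equation}

\appendix

\section{Cheeger constants and sign-weighted Laplacians}\label{app}

\subsection{Proof of Corollary~\ref{cor:cheeger}}
Let $C_k$ be the constant in \eqref{eq:Ck} for all weighted spaces. Cheeger's inequality \cite{Ch} says that the infimum of the isoperimetric ratio, over relatively compact smooth subsets of an open set $D$, is at most $2\sqrt{\lambda_1(D)}$. Its proof by the co-area formula applies equally with a weight. On a weighted manifold we therefore have $h_k\le2\sqrt{\fL_k}\le2\sqrt{C_k\lambda_k}$. This is the asserted bound, and \eqref{eq:hlower} shows that it is optimal.

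Given a finite graph, let $X$ be the associated metric graph with edges of unit length and the trivial bundle. Let $\sigma$ have density $w_{uv}$ on the edge $uv$, and let $\mu$ be the given measure on the vertices. Every Lipschitz function on $X$ satisfies
\[
 \sum_{uv}w_{uv}|f(u)-f(v)|^2\le\cE(f),
\]
with equality if $f$ is affine on each edge. Hence $\lambda_k(X)$ is the $k$th eigenvalue of the normalized Laplacian. For any $\Lambda>\fL_k(X)$, restriction to the vertices gives $k$ disjoint nonzero functions with discrete Rayleigh quotient at most $\Lambda$. By the discrete Cheeger inequality \cite[Section~2]{LOT}, the support of such a function contains a nonempty set $S$ with $w(\partial S)\le\sqrt{2\Lambda}\,\mu(S)$. Thus $h_k\le\sqrt{2\fL_k(X)}$, and the two parts of Theorem~\ref{thm:general} give the two statements about graphs. \qed

\subsection{Proof of Corollary~\ref{cor:DN}}
The partitions $\{D_i\}_{i=1}^k$ considered in \cite{BCHS} have Lipschitz cells. Their boundary set $\Gamma$ consists of smooth arcs, meeting at finitely many points $x_l\in\Omega$ and finitely many points of $\partial\Omega$. Each arc carries a sign $\chi_i$ for each adjacent cell $D_i$. The operator $-\Delta^\chi$ is associated with the form $\sum_i\int_{D_i}|\nabla u_i|^2$, where the $u_i\in H^1(D_i)$ vanish on $\partial\Omega$ and satisfy $\chi_iu_i=\chi_ju_j$ on common arcs. The partition is \emph{$\chi$-nodal} if, for signs that are valid in the sense of \cite{BCHS}, it is the nodal partition of an eigenfunction of $-\Delta^\chi$.

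Let $X=\Omega\setminus\{x_l\}$, with $\mu=\sigma$ equal to area. Gluing the trivial real line bundles over the cells by the factors $\chi_i\chi_j$ gives a flat bundle $\cL$ on $X$. The form domain of $-\Delta^\chi$ consists of the $H^1$ sections of $\cL$ that vanish on $\partial\Omega$. The space $\cS$ is dense in it: one truncates to a bounded section, applies logarithmic cutoffs at the finitely many endpoints of the arcs, and approximates in local trivializations. Hence $\lambda_j(X)=\lambda_j(-\Delta^\chi)$.

Replacing a section by its modulus does not increase its energy, by Lemma~\ref{lem:trunc}. Theorem~\ref{thm:general}(2) with $g=0$ now gives
\[
 \lambda_j(\Omega)\le\fL_j(\Omega)\le\fL_j(X)\le C\lambda_j(-\Delta^\chi).
\]
By \cite[Theorem~1.7]{BCHS}, the lowest label of $\lambda_*$ in the spectrum of $-\Delta^\chi$ is $k$ plus the number of negative eigenvalues of $\DN(\Gamma,\lambda_*,\chi)$, and its multiplicity is $1+\dim\ker\DN(\Gamma,\lambda_*,\chi)$. Therefore $\lambda_{k+p}(-\Delta^\chi)=\lambda_*$, and we take $j=k+p$. \qed

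\end{document}
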